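\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Cl}{\mathrm{Cl}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Mat}{Mat}

\numberwithin{equation}{section}
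\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title[Involutions of quiver varieties]{Involutions of quiver varieties and representations of symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the fixed-point subvarieties of Nakajima quiver varieties of type ADE under duality involutions realize the representations of the subalgebra $\fk$ in a quasi-split symmetric pair $(\fg,\fk)$. For involutions of orthogonal type we construct a homomorphism from $U(\fk)$ to the top homology of the Steinberg variety, proving a conjecture of Yiqiang Li in all types. For involutions of symplectic type a Clifford algebra must be adjoined, and spin representations appear. In a stable range, the convolution algebra is exactly the linear span of the symmetric subgroup $K$. It follows that every irreducible representation of $K$ is attached to a local system on a stratum, as in the Springer correspondence.
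\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and summary}

The homology of Nakajima's quiver varieties carries the finite-dimensional representations of a simply-laced simple Lie algebra $\fg$~\cite{nak98}. Passing to fixed-point subvarieties is a way to reach other Lie algebras. Henderson and Licata~\cite{hl} determined the fixed points of diagram automorphisms, which are quiver varieties again, and identified some of them with two-row Slodowy varieties of types C and D. To obtain general Slodowy varieties of classical type, Li~\cite{li} composed a diagram automorphism with transposition and with the reflection functor of the longest element of the Weyl group.

The resulting involutions $\sigma$ exist in every type ADE. Their fixed-point subvarieties, the \emph{$\sigma$-quiver varieties}, include moduli spaces of orthogonal and symplectic instantons on ALE spaces~\cite{nak25}. A representation theory of these varieties has to answer three questions.
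\begin{enumerate}
\item Which Lie algebra acts on their homology? Li conjectured that, for suitable $\sigma$, it is the subalgebra $\fk$ in a symmetric pair $(\fg,\fk)$.
\item Which representations occur?
\item Does this action account for the whole convolution algebra, so that the geometry produces \emph{irreducible} representations?
\end{enumerate}
We answer (1) in all types. The answer to (2) includes all irreducible representations of the symmetric subgroup, as well as the spin representations. We answer (3) affirmatively in a stable range.

\subsection{Results and outline}

Let $I$ be the set of nodes of the Dynkin diagram of $\fg$. Fix a diagram automorphism $a$ with $a^2=1$, and put $\tau=-w_0a$. Up to conjugacy there is a unique involution $\theta$ of $\fg$ that acts on a Cartan subalgebra as $-\tau$. Its fixed subalgebra $\fk$ is as follows.
\[
\begin{array}{c|ccccc}
 &\mathrm{A}_{m-1}&\mathrm{D}_n&\mathrm{E}_6&\mathrm{E}_7&\mathrm{E}_8\\ \hline
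\tau=1&\fso_m&\fso_n\oplus\fso_n&\mathfrak{sp}_8&\fsl_8&\fso_{16}\\
\tau\neq1&\mathfrak{s}(\mathfrak{gl}_{\lceil m/2\rceil}\oplus\mathfrak{gl}_{\lfloor m/2\rfloor})&\fso_{n-1}\oplus\fso_{n+1}&\fsl_6\oplus\fsl_2&&
\end{array}
\]

For an $I$-graded vector space $W$, let $\fM(W)$ be the union of the quiver varieties with framing $W$, and define $W^\vee$ by $W^\vee_i=W_{a(i)}^*$. A bilinear form on $W$ with the right symmetry determines an involution $\sigma$ of $\fM(W)$, and we put $X(W)=\fM(W)^\sigma$. Such \emph{formed spaces} come in two types, \emph{orthogonal} and \emph{symplectic}; see Section~\ref{sect:inv}. For any $I$-graded space $E$, the sum $E\oplus W\oplus E^\vee$ is a formed space of the same type as $W$.

We write $\cA(Y)$ for the top Borel--Moore homology of the Steinberg variety of $Y$, an algebra under convolution. Let $\Cl$ be the algebra generated by elements of square $1$ indexed by the set $I^\tau$ of $\tau$-fixed nodes, where two generators anticommute if their nodes are adjacent and commute otherwise.

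\begin{thm}\label{thm:main}
Let $W$ be a formed space such that $X(W)$ is nonempty.
\begin{enumerate}
\item If $W$ is of orthogonal type, there is an algebra homomorphism
\[\phi:U(\fk)\to\cA(X(W)).\]
\item If $W$ is of symplectic type, there is an algebra homomorphism
\[\phi:U(\fk)\to\cA(X(W))\otimes\Cl.\]
\item The homomorphisms for the spaces $E\oplus W\oplus E^\vee$ can be chosen so that
\[
H^*(X(E\oplus W\oplus E^\vee))\cong H^*(\fM(E))\otimes H^*(X(W))
\]
as $\fk$-modules, where in the symplectic case both sides are tensored with $\Cl$. In particular, they are injective on $\fk$ when $E\neq0$.
\end{enumerate}
\end{thm}

Parts (1) and (3) prove the conjecture stated in the introduction of~\cite{li}. The factor $\Cl$ cannot be omitted in the symplectic case; see Example~\ref{ex:ale}.

Let $G$ be the simply connected group of $\fg$, and let
\[
K=\{g\in G\mid \Ad(g)\theta=\theta\Ad(g)\},
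\]
a reductive group with Lie algebra $\fk$. Write $V(\nu)$ for the irreducible $G$-module of highest weight $\nu$, and put $\lambda_E=\sum_i(\dim E_i)\varpi_i$. Restriction to the fixed points of a torus defines a homomorphism
\[
\rho:\cA(X(E\oplus E^\vee))\to\cA(\fM(E))=\bigoplus_{\nu\le\lambda_E}\End V(\nu).
\]

\begin{thm}\label{thm:springer}
Work in the orthogonal type, and fix a dominant weight $\lambda$. Let $X=X(E\oplus E^\vee)$, where $\lambda_E-\lambda$ is in the root lattice and every $\dim E_i$ is sufficiently large. Then the image of $\cA(X)$ in $\bigoplus_{\nu\le\lambda}\End V(\nu)$ is the linear span of $K$.

Consequently, every irreducible $K$-submodule $M$ of $\bigoplus_{\nu\le\lambda}V(\nu)$ has the form
\[
M\cong\Hom_{\pi_1(\cO)}\bigl(\cL_y,H_{\mathrm{top}}(\pi^{-1}(y)\cap X)\bigr),\qquad y\in\cO,
\]
as an $\cA(X)$-module, for a unique stratum $\cO$ of the fixed locus in the affine quiver variety and a unique irreducible local system $\cL$ on $\cO$. Non-isomorphic modules $M$ give distinct pairs $(\cO,\cL)$.
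\end{thm}

Since $\lambda$ is arbitrary, this constructs every irreducible representation of $K$. The non-simply-laced algebras $\fso_{2n+1}$ and $\mathfrak{sp}_8$ are among those obtained. When $|I^\tau|\ge2$, the algebra $\fk$ is semisimple and $\pi_1(G^\theta)=\Z/2$. The representations that do not integrate to $G^\theta$ are then supplied by the other type.

\begin{thm}\label{thm:spin}
Suppose $|I^\tau|\ge2$, and work in the symplectic type. The irreducible $\fk$-modules occurring in the spaces $H^*(X(E\oplus E^\vee))\otimes\Cl$, as $E$ varies, are exactly the finite-dimensional irreducible $\fk$-modules that do not integrate to $G^\theta$.
\end{thm}

Theorem~\ref{thm:springer} also has a symplectic counterpart, contained in Theorem~\ref{thm:stable}.

In Section~\ref{sect:inv} we define the varieties and attach discrete labels to their components. Section~\ref{sect:steinberg} recalls stable envelopes and classical $r$-matrices. In Section~\ref{sect:action} we use the labels to choose the signs of the stable envelopes. With this choice, the four $r$-matrices of a two-dimensional torus satisfy three commutation relations, and these force the existence of $\phi$. Section~\ref{sect:conseq} proves Theorems~\ref{thm:springer} and~\ref{thm:spin}.

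\subsection{Relations to other work}

In type A with $a=1$, the $\sigma$-quiver varieties are partial resolutions of classical Slodowy slices~\cite{li}, and the representation theory belongs to the geometric Schur duality of~\cite{bklw}. As far as we know, Li's conjecture was open in general in types D and E.

The idea of applying the stable envelopes of Maulik and Okounkov~\cite{mo} to $X(W)$ is due to Li, who used it to define $K$-matrices and twisted Yangians. Nakajima~\cite{nak25} computed $K$-matrices in examples, and pointed out that the construction requires compatibility conditions on polarizations. Lemma~\ref{lem:walls} meets these conditions in all types, after passing to a trivial cover in the symplectic case.

Our extraction of a Lie algebra from classical $r$-matrices follows the pattern of~\cite[Chapter 5]{mo}. The twisted group algebra that we use is that of Frenkel and Kac~\cite{fk}, and operators like those in~\eqref{eqn:k} occur in the Knizhnik--Zamolodchikov equations of symmetric pairs~\cite{dnty}. In type A, the dichotomy between our two types parallels Wenzl's dualities for spin representations~\cite{wenzl} and the folding construction of Bodish, Elias and Rose~\cite{ber}.

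Two things are not done here. We do not determine the pair $(\cO,\cL)$ from the highest weight of $M$, and we make no claim of irreducibility outside the range of Theorem~\ref{thm:stable}.

\section{Involutions of quiver varieties}\label{sect:inv}

In this section we define $X(W)$, distinguish the two types, and introduce labels.

\subsection{Quiver varieties}

Let $\sP\supset\sQ$ be the weight and root lattices, with roots of square length $2$. Put
\[
\Lambda=\{(\lambda,\mu)\in\sP\times\sP\mid\lambda-\mu\in\sQ\},\qquad
n\bigl((\lambda,\mu),(\lambda',\mu')\bigr)=(\lambda,\lambda')-(\mu,\mu')\in\Z.
\]
We embed $\sQ$ in $\Lambda$ by $\gamma\mapsto(0,\gamma)$.

With the stability condition of~\cite{hl}, let $\fM(W)=\coprod_\bv\fM(\bv,W)$. Each nonempty $\fM(\bv,W)$ is connected~\cite{cb}. We call $x=(\lambda_W,\lambda_W-\sum v_i\alpha_i)\in\Lambda$ its \emph{class}; its dimension is $n(x,x)$. Let $\pi:\fM(W)\to\fM_0(W)$ be the projective map to the affine quiver variety, and let $\fL(W)=\pi^{-1}(0)$. \emph{Dilation} means the $\C^\times$-action that scales all the linear maps. It contracts $\fM_0(W)$ to $0$.

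The fixed locus in $\fM(W_1\oplus W_2)$ of the torus scaling $W_1$ is $\fM(W_1)\times\fM(W_2)$. On a component with classes $(x_1,x_2)$, the two weight spaces of the normal bundle have rank $n(x_1,x_2)$. The map $\fM_0(W_1)\times\fM_0(W_2)\to\fM_0(W_1\oplus W_2)$ is injective, because a point of $\fM_0(W)$ is determined by the maps $W_i\to W_j$ associated with paths~\cite{lus98}.

Let $\Pi$ be the preprojective algebra, and let $P(W)=\Pi\otimes_{\C^I}W$ be the projective module with head $W$. Then $\fL(W)$ is the variety of submodules $N\subset P(W)$, with $\bv=\dim P(W)/N$~\cite{lus98,lus00}.

\subsection{Duality}

Composing the reflection functor for $w_0$, transposition and the diagram automorphism $a$ gives an isomorphism
\[
D:\fM(W)\to\fM(W^\vee).
\]
We use the following properties. For the first two see~\cite[Section 2]{li} and~\cite{nak03}. The third is Lusztig's opposition~\cite{lus00}, identified with the reflection functor in~\cite[Section 9]{nak03}.
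\begin{enumerate}
\item[(D1)] $D$ is symplectic, commutes with dilation, and covers an isomorphism of affine quiver varieties. It is functorial for isomorphisms of $W$ and compatible with direct sums. It takes the class $x=(\lambda,\mu)$ to $\bar x=(a\lambda,-\tau\mu)$.
\item[(D2)] $D^2$ is induced by the map $\delta:W\to W^{\vee\vee}=W$ that acts on $W_i$ by a scalar $\delta_i$, independent of $W$.
\item[(D3)] There are perfect pairings $P(W)_i\times P(W^\vee)_{\tau i}\to\C$, functorial in $W$ and homogeneous for path length, such that $D(N)=N^\perp$ on $\fL(W)$.
\end{enumerate}
To explain (D2): the three constituents of $D$ commute and square to the identity, up to symplectic rescalings of the arrows. On a tree, such a rescaling is equivalent to a rescaling of the $W_i$.

Only the global scalars act trivially on $\fM(W)$ for all $W$. Since $D$ commutes with $D^2$, it follows that $\delta_i\delta_{a(i)}$ is independent of $i$. We rescale $\delta$ so that $\delta_i\delta_{a(i)}=1$.

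A \emph{formed space of sign $\epsilon=\pm1$} is an $I$-graded space $W$ with an isomorphism $f:W\to W^\vee$ such that $f^\vee\delta=\epsilon f$, where $f^\vee$ is the transpose. Then $\sigma=f^{-1}\circ D$ is an involution of $\fM(W)$, and we put $X(W)=\fM(W)^\sigma$.

For any $E$, we make $E\oplus E^\vee$ a formed space of sign $\epsilon$ by taking $f$ to be the identity on $E^\vee$ and $\epsilon\delta$ on $E$. The torus acting on $E\oplus W\oplus E^\vee$ with weights $1,0,-1$ commutes with $\sigma$, and
\begin{equation}\label{eqn:fixed}
\fM(E)\times X(W)\cong X(E\oplus W\oplus E^\vee)^{\C^\times},\qquad (p_1,p)\mapsto(p_1,p,Dp_1).
\end{equation}

\subsection{Orthogonal and symplectic types}

By (D3), a formed space $W$ gives a bilinear form on $P(W)$, and $\fL(W)^\sigma$ consists of the submodules with $N=N^\perp$. The form is nondegenerate on $P(W)_i$ for $i\in I^\tau$.

\begin{lem}\label{lem:type}
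Suppose $I^\tau\neq\emptyset$. For one value of $\epsilon$, the form on $P(W)_i$ is symmetric for all $W$ and all $i\in I^\tau$. For the other value it is always skew-symmetric.
\end{lem}

\begin{proof}
Applying the pairing twice, and identifying $W^{\vee\vee}$ with $W$ by $\delta$, gives a functorial linear automorphism of $P(W)_i$. It preserves path length, and it preserves $N_i$ for every submodule $N$. Taking $N$ to be the graph of a homomorphism, we see that it commutes with all homomorphisms of projective modules. So it is multiplication by an element of $\Pi$ of degree zero, hence a scalar. Thus the form on $P(W)_i$ is $\epsilon\epsilon_i$-symmetric for a sign $\epsilon_i$ depending only on $i$.

The subdiagram $I^\tau$ is connected, so it remains to compare adjacent nodes $i,j\in I^\tau$. Let $\lambda_W$ be the highest root. This $W$ admits a form of at least one sign: in types D and E it is one-dimensional, and in type A it has the shape $E\oplus E^\vee$, since $|I^\tau|\ge2$ forces $a\neq1$.

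The component of $\fM(W)$ of class $(\lambda_W,0)$ is the minimal resolution of a Kleinian singularity. Along its exceptional curve $C_i$ only $N_i$ varies, as a line in a two-dimensional subquotient of $P(W)_i$. So $\sigma$ preserves $C_i$, and fixes it pointwise if and only if the form on $P(W)_i$ is skew-symmetric. At the point $C_i\cap C_j$, the eigenvalues of $\sigma$ on the two tangent lines have product $1$, because $\sigma$ is symplectic. Hence $\epsilon_i=\epsilon_j$.
\end{proof}

We call the two cases \emph{orthogonal} and \emph{symplectic}. If $I^\tau=\emptyset$, both signs count as orthogonal.

\subsection{Labels}\label{subsect:labels}

Fix a formed space $W$ with $X(W)\neq\emptyset$, and fix a point $N^\circ\in\fL(W)^\sigma$, of class $x^\circ$. Put
\[
\sL=\Lambda/(1+\tau)\sQ.
\]
For $\gamma\in\sQ$ we have $\gamma-\bar\gamma=\gamma+\tau\gamma$. So $\omega+\bar\omega\in\Lambda$ is well defined for $\omega\in\sL$.

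A \emph{label} for a point of $X(E\oplus W\oplus E^\vee)$ of class $x$ is an element $\omega\in\sL$ with first coordinate $\lambda_E$ such that
\begin{equation}\label{eqn:label}
x=x^\circ+\omega+\bar\omega.
\end{equation}
Labels exist, because $x=\bar x$ and $\sQ^{-\tau}=(1-\tau)\sQ$. The labels of a given point form a torsor for $\sQ^\tau/(1+\tau)\sQ\cong(\Z/2)^{I^\tau}$. If $\omega$ is represented by $(\lambda_E,\lambda_E-\sum v_i\alpha_i)$, they are distinguished by the parities of the $v_i$ for $i\in I^\tau$.

In the symplectic type, let $Y(E)$ be the variety of all labelled points. It is a disjoint union of $2^{|I^\tau|}$ copies of $X(E\oplus W\oplus E^\vee)$.

In the orthogonal type, let $Y(E)=X(E\oplus W\oplus E^\vee)$, with a preferred label at each point, chosen as follows. Let $N'=P(E)\oplus N^\circ$. To a $\sigma$-fixed submodule $N$ we give the label satisfying
\[
v_i\equiv\dim N'_i/(N_i\cap N'_i)\pmod2\qquad(i\in I^\tau).
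\]
This parity is locally constant on the Lagrangian Grassmannian of a symmetric form. Dilation identifies the set of components of $Y(E)$ with that of its central fibre, so the labelling extends to a locally constant function on $Y(E)$.

In both types, \eqref{eqn:fixed} lifts to an isomorphism
\begin{equation}\label{eqn:fixedY}
\fM(E_1)\times Y(E)\cong Y(E_1\oplus E)^{\C^\times},
\end{equation}
under which a point of class $x_1$ and a point with label $\omega$ give a point with label $x_1+\omega$. In the orthogonal type this holds because
\[
(N_1\oplus N\oplus N_1^\perp)\cap(P(E_1)\oplus N')=N_1\oplus(N\cap N').
\]

\section{Steinberg algebras and classical $r$-matrices}\label{sect:steinberg}

In this section we collect what we need from~\cite{mo}. We do not know that $\cA(Y)$ acts faithfully on $H^*(Y)$, so we must work with cycles rather than operators.

\subsection{Steinberg algebras}

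Let $\Gamma$ be a reductive group acting compatibly on $\fM(W)$ and $\fM_0(W)$, preserving the symplectic form and commuting with dilation. Let $Y$ be a finite disjoint union of components of $\fM(W)^\Gamma$, with repetitions allowed. All our varieties are of this kind.

The Steinberg variety $Z=Y\times_{\fM_0(W)}Y$ is isotropic, because that of $\fM(W)$ is Lagrangian~\cite[Section 7]{nak98}. So $\pi$ is semismall on each component of $Y$, and each component is a symplectic resolution of its affinization. The algebra $\cA(Y)$ has as basis the Lagrangian components of $Z$. It contains the locally constant functions on $Y$, as combinations of components of the diagonal.

By a \emph{stratum} we mean a connected component of the $\Gamma$-fixed locus in a symplectic leaf of $\fM_0(W)$. Strata are smooth and even-dimensional. The Hamiltonian flows of $\Gamma$-invariant functions are transitive on each stratum and lift to $Y$. Hence, as in~\cite{kaledin}, $\pi$ is locally trivial over each stratum, and the closure of a stratum is a union of strata. By~\cite[Section 8.9]{cg},
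\begin{equation}\label{eqn:bm}
\cA(Y)\cong\prod_{(\cO,\cL)}\End\Hom_{\pi_1(\cO)}\bigl(\cL_y,H_{\mathrm{top}}(\pi^{-1}(y)\cap Y)\bigr).
\end{equation}
Here, on a component $Y'$ of $Y$, $H_{\mathrm{top}}$ means homology in degree $\dim_\C Y'-\dim_\C\cO$.

Let $\cE(Y)$ be the dilation-equivariant Borel--Moore homology of $Z$. It is a graded algebra whose degree zero part is $\cA(Y)$. Let $\hbar$ be a generator of $H^2_{\C^\times}(\mathrm{pt})$.

\begin{lem}\label{lem:hbar}
Multiplication by $\hbar$ is injective on $\cA(Y)\subset\cE(Y)$.
\end{lem}

\begin{proof}
The algebra $\cE(Y)$ is the equivariant Ext algebra of the semisimple perverse sheaf $\pi_*\C_Y[\dim Y]$. So it suffices to show that $\hbar\cdot\mathrm{id}$ is nonzero on each summand $\mathrm{IC}(\cO,\cL)$. Restricting to $\cO$ and taking the trace, we need $\hbar\neq0$ in $H^2_{\C^\times}(\cO)$.

This is clear for $\cO=\{0\}$. Otherwise $\cO/\C^\times$ is open in a projective variety, with complement of codimension at least $2$. It therefore contains a complete curve, on which $\hbar$ has nonzero degree.
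\end{proof}

\subsection{Restriction to fixed points}

Let $A\subset\prod_iGL(W_i)$ be a torus acting on $Y$. For a chamber $\fC$, let $\Stab_\fC$ be the stable envelope, normalized to contain each attracting manifold with coefficient $1$.

By a \emph{polarization} we mean a family of locally constant functions $\varepsilon_\fC:Y^A\to\C^\times$ such that
\begin{equation}\label{eqn:pol}
\varepsilon_{\fC'}=(-1)^d\varepsilon_\fC,
\end{equation}
where $d$ is the rank of the part of the normal bundle that is attracting for $\fC$ and repelling for $\fC'$. Any one $\varepsilon_\fC$ determines the rest. In~\cite{mo} the values are $\pm1$; allowing other values merely conjugates everything by a function.

\begin{prop}\label{prop:mo}
Fix a polarization.
\begin{enumerate}
\item There is a homomorphism $\Res:\cA(Y)\to\cA(Y^A)$ such that
\[
z\circ\Stab_\fC\varepsilon_\fC=\Stab_\fC\varepsilon_\fC\circ\Res(z)
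\]
for all $\fC$. On functions it is restriction. If $A'$ is the subtorus spanned by a face of $\fC$, then $\Res$ is the composite of the maps for $Y^{A'}\subset Y$ and $Y^A\subset Y^{A'}$, provided that $\varepsilon_\fC$ is the product of their polarizations.
\item If $A=\C^\times$, there is an element $r\in\cA(Y^A)$, the \emph{classical $r$-matrix}, which commutes with the image of $\Res$. It is unchanged if the action is inverted. Multiplying the polarization by a function $f$ replaces $r$ by $f^{-1}rf$.
\item Suppose $A$ has rank $2$. For a primitive character $\alpha$ defining a wall, let $r_\alpha=r_{-\alpha}$ be the classical $r$-matrix of $A/\ker\alpha$ acting on $Y^{\ker\alpha}$, polarized by $\varepsilon_\fC$ for a chamber $\fC$ adjacent to the wall. Let $\xi$ be a primitive cocharacter on a wall, with classical $r$-matrix $r_\xi\in\cA(Y^\xi)$. If the polarizations multiply as in \textup{(1)}, then
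\[
\Res(r_\xi)=\sum_{\alpha(\xi)>0}\frac{r_\alpha}{\alpha(\xi)}.
\]
In particular, this sum commutes with $r_{\alpha'}$ when $\alpha'(\xi)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Stable envelopes are Lagrangian cycles~\cite[Section 3.5]{mo}. The triangle lemma and the construction of $\Res$~\cite[Sections 3.6 and 4.6]{mo} are identities between such cycles, which follow from their uniqueness. This gives (1).

Restricting $\Stab_\fC\varepsilon_\fC$ to $Y^A\times Y^A$ gives an element $S_\fC\in\cE(Y^A)\otimes\C[\operatorname{Lie}A]$. Suppose $A=\C^\times$, with equivariant parameter $u$. The degree condition on stable envelopes and~\eqref{eqn:pol} give $S_\pm=e\cdot(1+O(u^{-1}))$, for the same $e$, which on each component is a nonzero multiple of a power of $u$. Moreover $S_+\equiv S_-$ modulo $\hbar$, in Borel--Moore homology, by~\cite[Section 3.7]{mo}. Hence
\[
R=S_-^{-1}S_+=1+\hbar r/u+O(u^{-2}),
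\]
and $r\in\cA(Y^A)$ is unique by Lemma~\ref{lem:hbar}. By (1), $R$ commutes with the image of $\Res$. So does $r$, again by Lemma~\ref{lem:hbar}. The other claims of (2) are immediate.

For (3), take chambers $\fC$ and $\fC'$ adjacent to $\xi$ and $-\xi$, on the same side of the line through $\xi$. By the triangle lemma, $S_{\fC'}^{-1}S_\fC$ is the product of the $R$-matrices of the walls separating $\fC$ from $\fC'$. It is also the conjugate of the $R$-matrix of $\xi$ by the stable envelope for $Y^A\subset Y^\xi$. Translate the equivariant parameter by $s\xi$, compare the coefficients of $s^{-1}$ at $s=\infty$, and cancel $\hbar$. The last claim is (2) applied to $Y^\xi$.
\end{proof}

\subsection{The case of quiver varieties}

Write $\cA(E)=\cA(\fM(E))$. Let $(y_s)$ be an orthonormal basis of $\fg$, and put $\Omega=\sum_sy_s\otimes y_s$. The first statement below is due to Nakajima~\cite{nak98,nak01}. The rest is~\cite[Chapter 5]{mo}, together with the identification of the Lie algebra in type ADE~\cite{mcbreen}; see also~\cite{nak13}.

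\begin{prop}\label{prop:quiver}
There are surjections $U(\fg)\to\cA(E)\cong\bigoplus_{\nu\le\lambda_E}\End V(\nu)$, such that the component of class $(\lambda_E,\mu)$ gives the weight space of weight $\mu$. Each $V(\nu)$ with $\nu\le\lambda_E$ occurs in $H^*(\fM(E))$. There is a bicharacter $\eta:\Lambda\times\Lambda\to\{\pm1\}$ satisfying
\begin{equation}\label{eqn:eta}
\eta(x,y)\eta(y,x)=(-1)^{n(x,y)}
\end{equation}
with the following property. For the torus scaling $E_1$ in $\fM(E_1\oplus E_2)$, and the polarization $\varepsilon_+=\eta(x_1,x_2)$, the map $\Res$ is induced by the coproduct $\Delta$ of $U(\fg)$. For a suitable normalization of $\hbar$, the classical $r$-matrix is
\[
r=(\lambda_{E_1},\lambda_{E_2})-\Omega.
\]
\end{prop}

Here $\eta$ is the parity of the rank of one weight space in the standard half of the tangent bundle. We use nothing about it except~\eqref{eqn:eta}. If $E\neq0$, then $\fg$ embeds in $\cA(E)$, meets the centre $Z(\cA(E))$ in $0$, and has this centre as its commutant.

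\section{The action of $\fk$}\label{sect:action}

In this section we prove Theorem~\ref{thm:main}. We keep the formed space $W$ and the varieties $Y(E)$ of \S\ref{subsect:labels}.

\subsection{The choice of polarization}\label{subsect:signs}

Let $\cC$ be the algebra with basis $c_x$ ($x\in\Lambda$) and product $c_xc_y=\eta(x,y)c_{x+y}$. Then $c_xc_y=(-1)^{n(x,y)}c_yc_x$. Since
\begin{equation}\label{eqn:parity}
n(x-\bar x,y)\equiv n(x,y+\bar y)\pmod 2,
\end{equation}
the elements $c_\gamma$ with $\gamma\in(1+\tau)\sQ$ commute with all $c_{\gamma'}$ with $\gamma'\in\sQ^\tau$. In particular they span a commutative subalgebra.

Choose a character of this subalgebra, and let $\Sigma$ be the induced $\cC$-module. It is graded by $\sL$, with one-dimensional pieces $\C e_\omega$. Define nonzero scalars by
\[
c_xe_\omega=\kappa(x,\omega)e_{x+\omega},\qquad
\kappa(x,y,\omega)=\kappa(x,y+\omega)\kappa(y,\omega).
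\]

\begin{lem}\label{lem:signs}
\begin{enumerate}
\item We have $\kappa(x,y,\omega)=\eta(x,y)\kappa(x+y,\omega)$. Consequently $\kappa(y,x,\omega)=(-1)^{n(x,y)}\kappa(x,y,\omega)$.
\item There is a function $h:\Lambda\to\C^\times$ with the following property. For fixed $\omega$, and $y$ in a fixed coset of $\sQ$, the ratio
\[
\kappa(x,y,\omega)\big/\bigl(\eta(x,\bar y)(-1)^{n(y,\omega+\bar\omega)}h(y)\bigr)
\]
depends only on $x+\bar y$.
\end{enumerate}
\end{lem}

\begin{proof}
The scalar $\kappa(x,y,\omega)$ is the coefficient in $c_xc_ye_\omega$, which gives (1).

For (2), note that $y-\bar y\in\sL$ depends only on the coset of $y$. Define $h$ by $c_{\bar y}^{-1}c_ye_0=h(y)e_{y-\bar y}$. Write $e_\omega=ce_0$, where $c$ is a multiple of some $c_z$ with $z$ lifting $\omega$. By~\eqref{eqn:parity},
\[
c_xc_ye_\omega=\eta(x,\bar y)\,c_{x+\bar y}\,c_{\bar y}^{-1}c_y\,c\,e_0
=\eta(x,\bar y)(-1)^{n(y,\omega+\bar\omega)}h(y)\;c_{x+\bar y}\,c\,e_{y-\bar y}.\qedhere
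\]
\end{proof}

We polarize the fixed locus~\eqref{eqn:fixedY} by $\varepsilon_+=\kappa(x_1,\omega)$. Proposition~\ref{prop:mo} then gives a homomorphism and a classical $r$-matrix, which we denote by
\[
\rho:\cA(Y(E_1\oplus E))\to\cA(E_1)\otimes\cA(Y(E)),\qquad k\in\cA(E_1)\otimes\cA(Y(E)).
\]

\subsection{The four walls}

Let $A=(\C^\times)^2$ act on $Y(E_1\oplus E_2\oplus E)$ by scaling $E_1$ and $E_2$, with weights $u_1$ and $u_2$. The fixed locus is $\fM(E_1)\times\fM(E_2)\times Y(E)$. On a component, let $x_1,x_2,x$ be the three classes, and let $\omega$ be the label of the last factor.

The weights of the normal bundle are among $\pm u_j$, $\pm2u_j$ and $\pm u_1\pm u_2$. We need three of the ranks.
\begin{itemize}
\item The weight $u_1-u_2$ has rank $n(x_1,x_2)$.
\item The weight $u_2$ has rank $n(x_2,x)$.
\item The weight $2u_2$ has a rank $\beta(x_2)$ that depends only on $x_2$.
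\end{itemize}
In the first two cases, $\sigma$ interchanges two summands of that rank in the normal bundle of the ambient quiver variety. In the third, the weight space is tangent to $X(E_2\oplus E_2^\vee)$.

Take the polarization equal to $\kappa(x_1,x_2,\omega)$ on the chamber $u_1>u_2>0$. Computing $\Res$ through the two faces of this chamber, and using Lemma~\ref{lem:signs}(1), gives
\begin{equation}\label{eqn:coassoc}
\Res=(1\otimes\rho)\rho=(\Delta\otimes1)\rho.
\end{equation}
In $\cA(E_1)\otimes\cA(E_2)\otimes\cA(Y(E))$, write $k_j$ for $k$ placed in the $j$th and last factors. We use similar notation for other elements.

\begin{lem}\label{lem:walls}
There is an involution $\theta$ of $\fg$, acting on the Cartan subalgebra as $-\tau$ and independent of $E_1,E_2,E$, such that the classical $r$-matrices of the four walls are
\[
r_{u_1}=k_1,\qquad r_{u_2}=k_2,\qquad r_{u_1-u_2}=c-\Omega,\qquad r_{u_1+u_2}=c'-\Omega^\theta.
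\]
Here $c,c'$ are scalars and $\Omega^\theta=(1\otimes\theta)\Omega$.
\end{lem}

\begin{proof}
A factor of the polarization that is constant on the components of $Y^{\ker\alpha}$ does not affect $r_\alpha$.

For the wall $u_2=0$, the fixed locus is $\fM(E_1)\times Y(E_2\oplus E)$. The factor $\kappa(x_1,x_2+\omega)$ is constant on its components, so $r_{u_2}=k_2$. For the wall $u_1=u_2$, the fixed locus is $\fM(E_1\oplus E_2)\times Y(E)$. Lemma~\ref{lem:signs}(1) and Proposition~\ref{prop:quiver} give $r_{u_1-u_2}=c-\Omega$.

By~\eqref{eqn:pol} and Lemma~\ref{lem:signs}(1), the polarization on the chamber $u_2>u_1>0$ is $\kappa(x_2,x_1,\omega)$. So the whole construction is symmetric in the indices $1$ and $2$. In particular $r_{u_1}=k_1$.

Now consider the wall $u_1+u_2=0$. The element $x_1+x_2\in\sL$ is determined by $x_1+\bar x_2$. Hence the fixed locus is $\fM(E_1\oplus E_2^\vee)\times Y(E)$, and it contains $Y^A$ by the map $(p_1,p_2,p)\mapsto((p_1,Dp_2),p)$. On the adjacent chamber $u_1>-u_2>0$, the polarization is
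\[
(-1)^{n(x_2,x)+\beta(x_2)}\kappa(x_1,x_2,\omega).
\]
By~\eqref{eqn:label} and Lemma~\ref{lem:signs}(2), up to a factor constant on the components of the fixed locus of the wall, this equals
\[
\eta(x_1,\bar x_2)\,\zeta(x_2),\qquad\text{where}\quad\zeta(y)=(-1)^{n(y,x^\circ)+\beta(y)}h(y).
\]
The function $\zeta$ does not depend on $E_1$, $E$ or $\omega$.

Define an algebra isomorphism $\theta_F:\cA(F^\vee)\to\cA(F)$ by $\theta_F(z)=\zeta^{-1}D^*(z)\zeta$. Proposition~\ref{prop:quiver} gives
\[
r_{u_1+u_2}=c'-(1\otimes\theta_{E_2})\Omega,\qquad c'=(\lambda_{E_1},a\lambda_{E_2}).
\]
By the symmetry in $1$ and $2$, the same element equals $c'-(\theta_{E_1}\otimes1)\Omega$. Thus
\[
\sum_sy_s\otimes\theta_{E_2}(y_s)=\sum_s\theta_{E_1}(y_s)\otimes y_s.
\]
When $E_1,E_2\neq0$, both sides must lie in $\fg\otimes\fg$. So each $\theta_{E_j}$ restricts to an automorphism of $\fg$, and $\theta_{E_2}$ is the adjoint of $\theta_{E_1}$ for the invariant form. The adjoint of an automorphism is its inverse. Taking $E_1=E_2$ shows that these automorphisms are involutions, and then that they all coincide. By (D1), this involution acts on the Cartan subalgebra as $-\tau$.
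\end{proof}

\begin{rmk}
The same calculation identifies the full $R$-matrices of the four walls. Going from a chamber to its opposite in the two possible ways therefore gives the reflection equation, in every type.
\end{rmk}

\subsection{Construction of the homomorphism}

Let $\fk=\fg^\theta$, with an orthonormal basis $(b_s)$, and put $m=\sum_sy_s\theta(y_s)\in U(\fg)$. This element is fixed by $\theta$ and by $K$. We have
\begin{equation}\label{eqn:m}
\Delta(m)=m_1+m_2+2\Omega^\theta,\qquad \Omega+\Omega^\theta=2\sum_sb_s\otimes b_s.
\end{equation}

\begin{thm}\label{thm:phi}
For each $E$ there is a Lie algebra homomorphism $\phi:\fk\to\cA(Y(E))$ such that, for all $E_1$,
\begin{equation}\label{eqn:k}
k=-2\sum_sb_s\otimes\phi(b_s)-\tfrac14m\otimes1+q,\qquad q\in Z(\cA(E_1))\otimes\cA(Y(E)).
\end{equation}
These homomorphisms satisfy
\begin{equation}\label{eqn:coprod}
\rho(\phi(b))=b\otimes1+1\otimes\phi(b)\qquad(b\in\fk).
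\end{equation}
\end{thm}

\begin{proof}
Take $E_1,E_2\neq0$. Apply the last claim of Proposition~\ref{prop:mo}(3) with $\xi=(1,1)$, $(1,-1)$ and $(1,0)$. By Lemma~\ref{lem:walls} we obtain
\begin{align}
[\,k_1+k_2-\tfrac12\Omega^\theta,\ \Omega\,]&=0,\label{eqn:I}\\
[\,k_1+k_2-\tfrac12\Omega,\ \Omega^\theta\,]&=0,\label{eqn:II}\\
[\,k_1-\Omega-\Omega^\theta,\ k_2\,]&=0.\label{eqn:III}
\end{align}

Put $\tilde k=k+\frac14m\otimes1$. The element $\Delta(m)$ commutes with $\Omega$. Applying $1\otimes\theta$, we see that $m_1+m_2+2\Omega$ commutes with $\Omega^\theta$. So~\eqref{eqn:I} and~\eqref{eqn:II} say that $\tilde k_1+\tilde k_2$ commutes with both $\Omega$ and $\Omega^\theta$.

Apply a linear functional to the last tensor factor of $\tilde k$, obtaining elements $z_j\in\cA(E_j)$. Commutation with $\Omega$ reads
\[
\sum_s[z_1,y_s]\otimes y_s=-\sum_sy_s\otimes[z_2,y_s].
\]
Hence $[z_j,\fg]\subset\fg$. Derivations of $\fg$ are inner, so $z_j$ is the sum of an element $y^{(j)}\in\fg$ and a central element. Commutation with $\Omega$ now gives $y^{(1)}=y^{(2)}$, and commutation with $\Omega^\theta$ gives $y^{(1)}=\theta(y^{(2)})$. This proves~\eqref{eqn:k}, for a linear map $\phi$ independent of $E_1$.

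By~\eqref{eqn:m} and~\eqref{eqn:k},
\begin{equation}\label{eqn:sum}
k_1-\Omega-\Omega^\theta=-2\sum_sb_s\otimes\bigl(b_s\otimes1+1\otimes\phi(b_s)\bigr)-\tfrac14m_1+q_1.
\end{equation}
Substitute this in~\eqref{eqn:III}. The term $m_1$ commutes with $k_2$, and $\fg$ meets $Z(\cA(E_1))$ in $0$. So
\[
[\,b\otimes1+1\otimes\phi(b),\ k\,]=0\qquad\text{for all }b\in\fk.
\]
Insert~\eqref{eqn:k} once more, use $[b,m]=0$, and again separate the component in $\fg$ from the central component. The result is
\[
\sum_s[b,b_s]\otimes\phi(b_s)+\sum_sb_s\otimes[\phi(b),\phi(b_s)]=0.
\]
By invariance of the form, the first sum equals $-\sum_sb_s\otimes\phi([b,b_s])$. Hence $\phi$ is a homomorphism.

Finally, Proposition~\ref{prop:mo}(3) with $\xi=(1,0)$ says that $(1\otimes\rho)(k)$ equals~\eqref{eqn:sum} up to adding a scalar. Comparing with~\eqref{eqn:k} for $Y(E_2\oplus E)$ gives~\eqref{eqn:coprod}.
\end{proof}

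\subsection{Proof of Theorem~\ref{thm:main}}\label{subsect:proof}

Part (1) is Theorem~\ref{thm:phi}, since $Y(E)=X(E\oplus W\oplus E^\vee)$ in the orthogonal type.

For part (2), observe that right multiplication by $c_\gamma$ is well defined on $\Sigma$ for $\gamma\in\sQ^\tau$. These operators span an algebra $\cD\cong\Cl$, and they permute the lines $\C e_\omega$ belonging to the labels of any given point. So we can regard $\cD$ as a subalgebra of $\cA(Y(E))$, consisting of correspondences that change the label and fix the point.

The polarization defining $\rho$ is given by left multiplication by $c_{x_1}$, which commutes with $\cD$. Hence
\begin{equation}\label{eqn:deck}
\rho(d)=1\otimes d\qquad(d\in\cD).
\end{equation}
Thus $1\otimes d$ commutes with $k$, and by~\eqref{eqn:k} $d$ commutes with $\phi(\fk)$.

For each class, the span of the $e_\omega$ over its labels is a free $\cD$-module of rank one. Write $X=X(E\oplus W\oplus E^\vee)$. Choosing generators identifies $\cA(Y(E))$ with $\cA(X)\otimes\End_\C(\cD)$, and the commutant of $\cD$ with $\cA(X)\otimes\cD^{\mathrm{op}}\cong\cA(X)\otimes\Cl$. It also identifies $H^*(Y(E))$ with $H^*(X)\otimes\Cl$. This proves (2).

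For part (3), recall that the equivariant cohomology of our varieties is free over that of a point, and that the stable envelope becomes an isomorphism after localization. It intertwines the action of $\cA(Y(E))$ with the action through $\rho$. This algebra is semisimple by~\eqref{eqn:bm}, so $H^*(Y(E))$ and $H^*(\fM(E))\otimes H^*(Y(0))$ are isomorphic modules over it. Now apply~\eqref{eqn:coprod}.\qed

\begin{ex}\label{ex:ale}
Let $\fg=\fsl_m$ with $m\ge3$ and $\tau=1$, and let $E$ be one-dimensional, at an end node. Then $\fM(E)$ consists of $m$ points, and $X(E\oplus E^\vee)$ lies in the minimal resolution of the singularity $\mathrm{A}_{m-1}$. The proof of Lemma~\ref{lem:type} describes the action of $\sigma$.

In the orthogonal type, $X(E\oplus E^\vee)$ consists of $m$ points. Its Steinberg algebra is $\Mat_m$, and $\phi$ is the vector representation of $\fso_m$.

In the symplectic type, $\sigma$ is the identity on the surface, and the Steinberg algebra is $\C\times\Mat_{m-1}$. For $m\ge7$ this algebra receives no nonzero homomorphism from $\fso_m$, so the factor $\Cl$ is necessary. By Theorem~\ref{thm:spin}, we get instead the tensor product of the vector representation with a spin representation.
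\end{ex}

\section{Consequences}\label{sect:conseq}

From now on $W=0$, so that $Y(E)$ is $X(E\oplus E^\vee)$ or its labelled cover. Put $\bS=H^*(Y(0))$, and write $\phi_0:\fk\to\cA(Y(0))=\End\bS$ for the action.

In the orthogonal type $\bS=\C$, and $\phi_0$ is a character. We subtract this character from every $\phi$, so that $\phi_0=0$. This preserves~\eqref{eqn:coprod}. In the symplectic type, $\bS$ is the span of the $e_\omega$ for $\omega\in\sQ^\tau/(1+\tau)\sQ$.

Let $T\subset G$ be the maximal torus. An element $t\in T\cap K$ is trivial on $(1+\tau)\sQ$. So it defines a locally constant function $t_E$ on $Y(E)$, with value $\mu(t)$ at the label $(\lambda_E,\mu)$. By~\eqref{eqn:fixedY},
\begin{equation}\label{eqn:torus}
\rho(t_E)=t\otimes t_0.
\end{equation}
This element commutes with $k$, so~\eqref{eqn:k} gives
\begin{equation}\label{eqn:graded}
t_0\,\phi_0(b)\,t_0^{-1}=\phi_0(\Ad(t)b)\qquad(b\in\fk).
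\end{equation}

\subsection{Spin representations}

For $i\in I^\tau$, choose Chevalley generators with $\theta(e_i)=f_i$, and put $g_i=e_i+f_i\in\fk$.

\begin{lem}\label{lem:spin}
Suppose $|I^\tau|\ge2$, and work in the symplectic type. For each $i\in I^\tau$, the operator $\phi_0(g_i)$ is a multiple of left multiplication by $c_{\alpha_i}$, and its square is $\frac14$.
\end{lem}

\begin{proof}
By~\eqref{eqn:graded}, $\phi_0(g_i)$ shifts labels by $\alpha_i$. It commutes with $\cD$, so it is a multiple of $c_{\alpha_i}$.

For adjacent $i,j\in I^\tau$ we have $[g_i,[g_i,g_j]]=g_j$. Since $c_{\alpha_i}$ and $c_{\alpha_j}$ anticommute, this gives $4\phi_0(g_i)^2\phi_0(g_j)=\phi_0(g_j)$. As $I^\tau$ is connected, either the lemma holds or all the $\phi_0(g_i)$ vanish.

Suppose they vanish. Take adjacent $i,j\in I^\tau$ and a space $E$ with $E_j\neq0$, and put $z=\exp(\pi\sqrt{-1}\,\phi(g_i))\in\cA(Y(E))$. In $G$ we have $\exp(\pi\sqrt{-1}\,g_i)=\alpha_i^\vee(-1)$. So, by~\eqref{eqn:coprod}, $\rho(z)$ is the function $f=(-1)^{(\mu,\alpha_i)}$ on the fixed locus $\fM(E)\times Y(0)$.

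On localized equivariant cohomology, $z$ equals both $\Stab_+f\Stab_+^{-1}$ and $\Stab_-f\Stab_-^{-1}$. For the decomposition by fixed components, these operators are block triangular in opposite directions, with diagonal $f$. So $z$ acts as multiplication by $f$. The degree zero part of $z(1)$ is therefore a locally constant function on $Y(E)$ extending $f$.

Now choose a submodule $N\subset P(E)$ whose quotient is one-dimensional, at the node $j$. In $P(E\oplus E^\vee)$, the subquotient $N^\perp/N$ is a symplectic plane at the node $j$. Its lines form a projective line in $X(E\oplus E^\vee)$, which lifts to $Y(E)$. This line joins fixed points with $\mu=\lambda_E$ and $\mu=\lambda_E-\alpha_j$, where $f$ takes opposite values. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spin}]
The element $\exp(2\pi\sqrt{-1}\,g_i)$ of the universal cover of $G^\theta$ maps to $1$ in $G^\theta$. By Lemma~\ref{lem:spin}, it acts as $-1$ on $\bS$. So it generates $\pi_1(G^\theta)=\Z/2$, and it acts as $-1$ on $H^*(Y(E))\cong H^*(\fM(E))\otimes\bS$.

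Conversely, suppose it acts as $-1$ on an irreducible module $M$. Then $M\otimes\bS^*$ is a $G^\theta$-module, so it has a constituent in common with some $V(\nu)$. Hence $M$ occurs in $V(\nu)\otimes\bS$, which occurs in $H^*(Y(E))$ when $\lambda_E=\nu$.
\end{proof}

\subsection{The convolution algebra in the stable range}

Assume that the type is orthogonal, or that it is symplectic and $|I^\tau|\ge2$. Put
\[
\widehat K=\{(g,s)\in K\times GL(\bS)\mid s\,\phi_0(b)\,s^{-1}=\phi_0(\Ad(g)b)\text{ for all }b\in\fk\}.
\]
In the orthogonal type this is just $K\times\C^\times$.

\begin{thm}\label{thm:stable}
Fix a dominant weight $\lambda$. If $\lambda_E-\lambda\in\sQ$ and every $\dim E_i$ is sufficiently large, then the image of $\cA(Y(E))$ under $\rho$ in $\bigoplus_{\nu\le\lambda}\End(V(\nu)\otimes\bS)$ is the linear span of $\widehat K$.
\end{thm}

\begin{proof}
First we show that the image contains $\widehat K$. By~\cite[Proposition 1]{kr}, applied to the adjoint group, $K=K^\circ(T\cap K)$. By~\eqref{eqn:coprod}, the image contains $\exp b\otimes\exp\phi_0(b)$ for $b\in\fk$. By~\eqref{eqn:torus}, it contains $t\otimes t_0$ for $t\in T\cap K$. These elements lie in $\widehat K$, and they generate a subgroup that maps onto $K$.

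It remains to treat the elements $(1,s)$ with $s\in\End_\fk\bS$. In the orthogonal type $s$ is a scalar. In the symplectic type, Lemma~\ref{lem:spin} shows that $s$ commutes with all the $c_{\alpha_i}$ for $i\in I^\tau$. So $s\in\cD$, and~\eqref{eqn:deck} applies.

For the opposite inclusion, let $\C[G]_{\le\nu}$ be the span of the matrix coefficients of the $V(\nu')$ with $\nu'\le\nu$. Put
\[
\mathbf O=\C[G]\otimes(\End\bS)^*,\qquad\mathbf O_{\le\nu}=\C[G]_{\le\nu}\otimes(\End\bS)^*.
\]
We regard elements of $\mathbf O$ as functions of $(g,s)\in G\times\End\bS$ that are linear in $s$. Then $\cA(E)\otimes\End\bS$ is dual to $\mathbf O_{\le\lambda_E}$, and $\Delta$ is dual to multiplication of functions.

Fix a one-dimensional graded space $F$. Let $J_0\subset\mathbf O$ be the span of the coefficients of
\[
[\,g\otimes g\otimes s,\ \Omega^\theta\,]\quad\text{and}\quad[\,g\otimes g\otimes s,\ k_2\,],
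\]
computed in $\cA(F)\otimes\cA(F)\otimes\End\bS$. Put $J=\C[G]\cdot J_0$. We claim that $J$ contains every element of $\mathbf O$ that vanishes on $\widehat K$.

The stabilizer of $\Omega^\theta$ in $G$ is $K$, and it is reduced because the characteristic is zero. So the first commutator generates $I_K\mathbf O$, where $I_K$ is the ideal of $K$. Modulo this submodule, $g$ commutes with $m$. By~\eqref{eqn:k}, the second commutator then yields the equations
\[
s\,\phi_0(b)=\phi_0(\Ad(g)b)\,s\qquad(b\in\fk).
\]
These equations are linear in $s$. They have an invertible solution for each $g\in K$, so their rank is constant. Thus they define a subbundle of $K\times\End\bS$, spanned by $\widehat K$, and they generate all the linear functions vanishing on it. This proves the claim.

Write $E=E'\oplus F\oplus F$, and let $z\in\cA(Y(E))$. By~\eqref{eqn:coassoc}, the image of $\rho(z)$ in $\cA(E')\otimes\cA(F)\otimes\cA(F)\otimes\End\bS$ is obtained by applying $\rho$ three times. By Proposition~\ref{prop:mo} and Lemma~\ref{lem:walls}, it commutes with $\Omega^\theta$ and $k_2$, placed in the last three factors. In other words, the functional $\rho(z)$ annihilates $\C[G]_{\le\lambda_{E'}}\cdot J_0$.

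The space $J\cap\mathbf O_{\le\lambda}$ is finite-dimensional. The centre of $G$ acts on each of $\mathbf O_{\le\lambda}$ and $J_0$ by a single character. Therefore
\[
J\cap\mathbf O_{\le\lambda}\subset\C[G]_{\le\lambda_{E'}}\cdot J_0
\]
as soon as $\lambda_E-\lambda\in\sQ$ and every $\dim E'_i$ is large. For such $E$, the functional $\rho(z)$ annihilates every element of $\mathbf O_{\le\lambda}$ that vanishes on $\widehat K$. So its restriction to $\mathbf O_{\le\lambda}$ is a linear combination of evaluations at points of $\widehat K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:springer}]
The first statement is the orthogonal case of Theorem~\ref{thm:stable}. It shows that $K$ and $\cA(X)$ have the same submodules in $\bigoplus_{\nu\le\lambda}V(\nu)$, and the same homomorphisms between them. So the irreducible $K$-submodules are simple $\cA(X)$-modules, and non-isomorphic ones remain non-isomorphic. The simple $\cA(X)$-modules are classified by~\eqref{eqn:bm}. By~\eqref{eqn:coprod}, the action of $\fk$ on $M$ is the geometric action $\phi$.
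\end{proof}

\begin{thebibliography}{99}

\bibitem{bklw} H.~Bao, J.~Kujawa, Y.~Li and W.~Wang, \emph{Geometric Schur duality of classical type}, Transform. Groups \textbf{23} (2018), 329--389.

\bibitem{ber} E.~Bodish, B.~Elias and D.~E.~V.~Rose, \emph{Spin link homology}, preprint, 2024.

\bibitem{cg} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem{cb} W.~Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. \textbf{126} (2001), 257--293.

\bibitem{dnty} K.~De Commer, S.~Neshveyev, L.~Tuset and M.~Yamashita, \emph{Ribbon braided module categories, quantum symmetric pairs and Knizhnik--Zamolodchikov equations}, Comm. Math. Phys. \textbf{367} (2019), 717--769.

\bibitem{fk} I.~Frenkel and V.~Kac, \emph{Basic representations of affine Lie algebras and dual resonance models}, Invent. Math. \textbf{62} (1980), 23--66.

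\bibitem{hl} A.~Henderson and A.~Licata, \emph{Diagram automorphisms of quiver varieties}, Adv. Math. \textbf{267} (2014), 225--276.

\bibitem{kaledin} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006), 135--156.

\bibitem{kr} B.~Kostant and S.~Rallis, \emph{Orbits and representations associated with symmetric spaces}, Amer. J. Math. \textbf{93} (1971), 753--809.

\bibitem{li} Y.~Li, \emph{Quiver varieties and symmetric pairs}, Represent. Theory \textbf{23} (2019), 1--56.

\bibitem{lus98} G.~Lusztig, \emph{On quiver varieties}, Adv. Math. \textbf{136} (1998), 141--182.

\bibitem{lus00} G.~Lusztig, \emph{Remarks on quiver varieties}, Duke Math. J. \textbf{105} (2000), 239--265.

\bibitem{mo} D.~Maulik and A.~Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque \textbf{408} (2019).

\bibitem{mcbreen} M.~McBreen, \emph{Quantum cohomology of hypertoric varieties and geometric representations of Yangians}, Ph.D. thesis, Columbia University, 2013.

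\bibitem{nak98} H.~Nakajima, \emph{Quiver varieties and Kac--Moody algebras}, Duke Math. J. \textbf{91} (1998), 515--560.

\bibitem{nak01} H.~Nakajima, \emph{Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. \textbf{14} (2001), 145--238.

\bibitem{nak03} H.~Nakajima, \emph{Reflection functors for quiver varieties and Weyl group actions}, Math. Ann. \textbf{327} (2003), 671--721.

\bibitem{nak13} H.~Nakajima, \emph{Quiver varieties and tensor products, II}, in: Symmetries, integrable systems and representations, Springer, 2013, 403--428.

\bibitem{nak25} H.~Nakajima, \emph{Instantons on ALE spaces for classical groups, involutions on quiver varieties, and quantum symmetric pairs}, preprint, 2025.

\bibitem{wenzl} H.~Wenzl, \emph{Dualities for spin representations}, preprint, 2020.

\end{thebibliography}

\end{document}
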